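\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\A{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\bP{{\bf P}}
\def\bu{{\bf u}}
\def\be{{\bf e}}
\def\cP{{\mathcal P}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\cO{{\mathcal O}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cR{{\mathcal R}}
\def\Sel{{\rm Sel}}
\def\Frob{{\rm Frob}}
\def\inv{{\rm inv}}
\def\vol{{\rm vol}}

\title{Random pencils of Hesse and diagonal cubics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Hasse principle for 100\% of the varieties
$P_1x^3+P_2y^3+P_3z^3+P_4xyz=0$, and for 100\% of the varieties
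$P_1x^3+P_2y^3+P_3z^3=0$, where the $P_j$ are integer polynomials of arbitrary fixed
positive degrees in any number of variables. Among them are non-isotrivial genus one
pencils of Kodaira dimension one and arbitrarily large geometric genus.
For the K3 surfaces given by quadratic polynomials in one variable
we also obtain Zariski density of rational points.
The proof uses the recent $3$-converse theorem for elliptic curves.
\end{abstract}

\section*{Introduction}

The Hasse principle holds for 100\% of Fano hypersurfaces over $\Q$, by the work of
Browning, Le Boudec and Sawin \cite{BLS} and of Browning and Zanoli \cite{BZ}.
Frei and Sofos \cite{FS} proved the same for diagonal conic bundles over the projective
line with coefficients of arbitrary fixed degrees, after Skorobogatov and Sofos \cite{SS1}
had found rational points on a positive proportion of them.
All these varieties are geometrically rationally connected.
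For pencils of curves of genus one the main tool is Swinnerton-Dyer's descent
\cite{CSS,SD}. In general it requires two conjectures, Schinzel's
Hypothesis (H) and the finiteness of Tate--Shafarevich groups.

In this paper we consider the equation
\begin{equation}\label{main-eq}
P_1(t)x^3+P_2(t)y^3+P_3(t)z^3+P_4(t)xyz=0,
\end{equation}
where $t=(t_1,\ldots,t_k)$ and the $P_j$ are integer polynomials of arbitrary fixed
positive degrees, ordered by height. We also consider the diagonal family, in which $P_4=0$.
We prove that in each family a positive proportion of the equations are everywhere locally
soluble, and that 100\% of these have rational solutions, see Theorem \ref{main}.
No condition other than local solubility is imposed.

The fibres need not satisfy the Hasse principle, since Selmer's cubic is one of them.
When all the degrees equal $d$, a general equation (\ref{main-eq}) defines a smooth
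hypersurface of bidegree $(d,3)$ in $\PP^k\times\PP^2$. For $k=1$ this is a K3 surface
if $d=2$, and a surface of Kodaira dimension one and geometric genus $d-1$ if $d\geq3$.
For $k=2$ and $d=3$ it is a Calabi--Yau threefold. The fibration is non-isotrivial in the
first family. In the K3 case rational points are Zariski dense on 100\% of the everywhere
locally soluble surfaces, see Corollary \ref{k3}.

We do not assume Hypothesis (H). In place of the finiteness of Tate--Shafarevich groups we
use the $3$-converse theorem, as do Colliot-Th\'el\`ene and Skorobogatov in \cite{CS}.
This result is quoted from the recent preprint \cite{OA}. For the diagonal family the
case of complex multiplication suffices, and it is also the subject of the earlier
preprints \cite{Kr,FW}. The converse is stated as Theorem \ref{converse} and is used only in
Lemma \ref{criterion}, where finiteness of the $3$-primary part of the Tate--Shafarevich
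group would serve equally well.

In the first section we reduce the theorem to the construction of well distributed sets
of soluble cubics. The reduction is a second moment argument over the coefficients, of the
kind used in \cite{SS1,BST,FS}. The second section recalls descent by $3$-isogeny and
provides auxiliary primes.

In the third section we treat Hesse cubics. Following Swinnerton-Dyer, we use auxiliary
primes to cut down the Selmer group. The circle method then makes three coefficients and the
remaining factor of the discriminant prime, up to fixed factors.

The last section deals with diagonal cubics. Here local conditions can force the isogeny Selmer
group of every fibre to be large, so we carry out the second descent of Cassels \cite{Ca1}.
Controlling the Cassels--Tate pairing of twists by Frobenius elements is
part of Smith's method \cite{Sm,MS}, which Koymans and Smith \cite{KS} applied to these curves.
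We prescribe the resulting symbols by expanding in characters and applying a bilinear
estimate, as is done for Legendre symbols in \cite[Thm.~1.1]{SS2}.

\section{Hasse principle with probability one}

Throughout, $n$ is $3$ or $4$. For $\bu=(u_1,\ldots,u_n)$ let $C_\bu$ be the plane cubic
$$u_1x^3+u_2y^3+u_3z^3+u_4xyz=0,$$
where we put $u_4=0$ if $n=3$. Define
$$F_j(\bu)=u_j\quad(j=1,2,3),\qquad F_4(\bu)=u_4^3+27u_1u_2u_3,\qquad F=F_1\cdots F_n.$$
In characteristic different from $3$ the curve $C_\bu$ is smooth if and only if
$F(\bu)\neq0$. For a prime $p>3$ we have
\begin{equation}\label{count}
\#\{\bu\in\F_p^n:F(\bu)\neq0\}=(p-1)^n,
\end{equation}
because $F_4$ has $(p-1)^3$ zeros with $u_1u_2u_3\neq0$.

Fix positive integers $k,d_1,\ldots,d_n$. For a ring $R$ let $\cP(R)$ be the set of
$n$-tuples $\bP=(P_1,\ldots,P_n)$ of polynomials in $R[t_1,\ldots,t_k]$ with
$\deg P_j\leq d_j$. Densities in $\cP(\Z)$ refer to the height $|\bP|$, the largest
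absolute value of a coefficient. Let $X_\bP\subset\A^k\times\PP^2$ be the union of the
curves $C_{\bP(t)}$ with $F(\bP(t))\neq0$. When it is non-empty, $X_\bP$ is smooth and
geometrically integral, it has real points, and it has a $\Q_\ell$-point if and only if
a smooth projective model has one. Let $\rho_\ell$ be the normalised Haar measure of
$$\cO_\ell=\{\bP\in\cP(\Z_\ell):X_\bP(\Q_\ell)\neq\emptyset\}.$$

\begin{theo}\label{main}
The set of $\bP\in\cP(\Z)$ such that $X_\bP$ is everywhere locally soluble has density
$\prod_\ell\rho_\ell>0$. Let $B>0$. For $100\%$ of $\bP$ in this set there are at least
$(\log|\bP|)^B$ points $t\in\Q^k$ such that $C_{\bP(t)}$ is smooth and has infinitely
many rational points. In particular, $X_\bP$ and its smooth projective models satisfy
the Hasse principle for $100\%$ of $\bP\in\cP(\Z)$.
\end{theo}

The proof is organised around the following notion.

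\begin{defi}\label{prog}{\rm
A {\em progression} is a residue class $\Omega\subset\Z^n$ modulo an integer $M>1$,
together with non-zero integers $c_1,\ldots,c_n$ composed of primes dividing $M$, such that
$$f_j(\bu):=F_j(\bu)/c_j$$
is an integer coprime to $M$ for all $j$ and all $\bu\in\Omega$.
We write $\Omega_\ell$ for the closure of $\Omega$ in $\Z_\ell^n$.
The progression is {\em soluble} if there is a function $\Phi\colon\Omega\to\R_{\geq0}$
with the following properties.

(i) If $\Phi(\bu)\neq0$, then $C_\bu(\Q)$ is infinite.

(ii) We have $\Phi(\bu)\ll(\log(2+|\bu|))^n$.

(iii) Let $A>0$ and $Y\geq3$, let $q\leq(\log Y)^A$ be a positive multiple of $M$, and let
$\bu_0\in\Omega$. For any box $\cB\subset[-Y,Y]^n$ on which all the $f_j$ are positive,
\begin{equation}\label{equi}
\sum_{\substack{\bu\in\cB\\ \bu\equiv\bu_0\bmod q}}\Phi(\bu)
=\delta\,\frac{\vol(\cB)}{\varphi(q)^n}+O_A\left(\frac{Y^n}{(\log Y)^A}\right),
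\end{equation}
where $\delta=1$ if all the $f_j(\bu_0)$ are coprime to $q$, and $\delta=0$ otherwise.
The implied constants may depend on the progression.}
\end{defi}

The next statement is proved in Section \ref{sec-hesse} for $n=4$ and in
Section \ref{sec-diag} for $n=3$.

\begin{prop}\label{exist}
Let $S_0$ be a finite set of primes containing $2$ and $3$, let $D$ be a positive integer
composed of primes of $S_0$, and let $\varepsilon_1,\ldots,\varepsilon_n\in\{\pm1\}$.
For $\ell\in S_0$ let $\bu^{(\ell)}\in\Z_\ell^n$ be such that $C_{\bu^{(\ell)}}$ is smooth
and has a $\Q_\ell$-point. Then for almost all
$(\bP_q)\in\prod_{q\notin S_0}\cP(\Z_q)$, in the sense of Haar measure, there is a soluble
progression such that

{\rm (a)} $c_j$ has sign $\varepsilon_j$ for every $j$;

{\rm (b)} every $\ell\in S_0$ divides $M$, and $\bu^{(\ell)}\in\Omega_\ell$;

{\rm (c)} $\Omega_q$ meets $D\,\bP_q(\Z_q^k)$ for every prime $q\notin S_0$ dividing $M$.
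\end{prop}

\subsection*{Averaging over the coefficients}

Write $\be=(1,0,\ldots,0)\in\Z^k$. An integer is $w$-smooth if it has no prime factor
greater than $w$.

\begin{prop}\label{disp}
Fix a soluble progression, $w\geq5$, positive integers $D,M',M''$, and $\tau\in\Q^k$.
Assume that $MDM'M''$ and the denominators of $\tau$ are $w$-smooth. Put
$$\bu(\bP,s)=D\,\bP(\tau+M''s\be).$$
Let $\cC\subset\cP(\Z)$ be a residue class modulo $M'$, and let $\cR\subset\cP(\R)$
be a compact box of positive volume. Assume that

{\rm (a)} for all $\bP\in\cC$ and $s\in\Z$ we have $\bu(\bP,s)\in\Omega$, and no
prime $p\leq w$ divides any $f_j(\bu(\bP,s))$;

{\rm (b)} there is an $s_0$ such that $f_j(\bu(\bP,s))>0$ for all $j$, all $\bP\in\cR$
and all $s\geq s_0$.

\noindent Let $B>0$. As $H\to\infty$, the proportion of $\bP\in\cC\cap H\cR$ for which
$\Phi(\bu(\bP,s))\neq0$ for fewer than $(\log H)^B$ integers $s$ is
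$O(1/w)+o(1)$, with an absolute implied constant.
\end{prop}
{\em Proof.} Put $L=\log H$, $x=\lfloor L^{B+2n+1}\rfloor$,
$\mathfrak S=\prod_{p\leq w}(1-1/p)^{-n}$, and
$$\theta(\bP)=\sum_{x<s\leq2x}\Phi(\bu(\bP,s)).$$
Let $\mathbb E$ denote the average over $\cC\cap H\cR$. We claim that, uniformly for distinct
integers $s,s'\in(x,2x]$,
\begin{equation}\label{pair}
\mathbb E\,\Phi(\bu(\bP,s))\Phi(\bu(\bP,s'))
=\mathfrak S^2\prod_{p\mid s-s',\ p>w}(1-1/p)^{-n}+o(1).
\end{equation}

Fix all the coefficients of each $P_j$ except the constant term and the coefficient of $t_1$.
Then $(\bu,\bu')=(\bu(\bP,s),\bu(\bP,s'))$ is an invertible affine function of the remaining
$2n$ coefficients. As these run over their residue classes modulo $M'$, the point
$(\bu,\bu')$ runs over a coset $\Xi\subset\Z^{2n}$ of a product of $n$ sublattices of $\Z^2$,
each of index $(DM')^2M''|s-s'|$. Hence $\Xi$ is a union of residue classes modulo
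$$q=M(DM')^2M''|s-s'|\prod_{p\leq w}p\ \ll\ x.$$
The condition $\bP\in H\cR$ says that $(\bu,\bu')$ lies in a convex body
$K\subset[-Y,Y]^{2n}$, where $H\leq Y\leq HL^{O(1)}$. By counting the coefficients we get
$$\#(\Xi\cap K)=(1+O(1/H))\,\vol(K)/\det\Xi\asymp H^{2n}.$$
The $f_j$ are homogeneous, so (b) shows that $f_j(\bu)$ and $f_j(\bu')$ are positive on $K$.

Cover $K$ by a grid of cubes of side $YL^{-A}$. The cubes meeting the boundary of $K$
have total volume $O(Y^{2n}L^{-A})$ and contribute $O(Y^{2n}L^{2n-A})$ to the sum of
$\Phi(\bu)\Phi(\bu')$. For large $A$ this is $o(H^{2n})$. Each of the other cubes in $K$
is a product of two boxes. To these we apply (\ref{equi}), with a much larger exponent, in
each residue class modulo $q$. It follows that the average of $\Phi(\bu)\Phi(\bu')$ over
$\Xi\cap K$ is $(q/\varphi(q))^{2n}\pi+o(1)$, where $\pi$ is the proportion of the
classes in $\Xi$ on which all $f_j(\bu)$ and $f_j(\bu')$ are coprime to $q$.

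By (a) the primes $p\leq w$ impose no condition. A prime $p>w$ divides $q$ if and only if it
divides $s-s'$. In that case $\bu\equiv\bu'\bmod p$ on $\Xi$, and $\bu$ is uniformly distributed
modulo the product of all such primes. By (\ref{count}) each of them contributes the factor
$(1-1/p)^n$ to $\pi$. This proves (\ref{pair}). The same argument, varying only the
constant terms, gives $\mathbb E\,\Phi(\bu(\bP,s))=\mathfrak S+o(1)$.

Let $g$ be the multiplicative function supported on the square-free products of primes $p>w$
with $g(p)=(1-1/p)^{-n}-1$. The product in (\ref{pair}) equals $\sum_{h\mid s-s'}g(h)$,
and there are at most $x^2/h$ pairs $s\neq s'$ with $h\mid s-s'$. The terms of $\theta^2$ with $s=s'$
contribute $O(xL^{2n})=o(x^2)$. Therefore
$$\mathbb E\,\theta=(\mathfrak S+o(1))x,\qquad
\mathbb E\,\theta^2\leq\mathfrak S^2x^2\prod_{p>w}\left(1+\frac{g(p)}p\right)+o(x^2).$$
The last product is $1+O(1/w)$. By Chebyshev's inequality $\theta(\bP)\geq\mathfrak Sx/2$
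outside a proportion $O(1/w)+o(1)$. Each term of $\theta(\bP)$ is $O(L^n)$,
so the result follows. \hfill$\Box$

\medskip

\noindent{\em Proof of Theorem} \ref{main}.
The set $\cO_\ell$ is open by the implicit function theorem. It is non-empty, since
we can take $C_{\bP(0)}$ to be the Fermat cubic. By Macintyre's quantifier elimination \cite{Mac} it is
a finite Boolean combination of sets on which a polynomial is an $m$-th power, for various $m$.
Hence its boundary lies in a hypersurface and has measure zero.

Modulo $p$ the vectors $\bP(0)$ and $\bP(\be)$ are independent and uniformly distributed.
By (\ref{count}),
\begin{equation}\label{rare}
F(\bP(0))\equiv F(\bP(\be))\equiv0\bmod p\quad\text{with probability }O(p^{-2}).
\end{equation}
A plane cubic with smooth reduction has a $\Q_p$-point, so $\rho_p=1-O(p^{-2})$.
Thus $\prod_\ell\rho_\ell>0$.

Let $z>6\max d_j$ and let $S_0$ be the set of primes $\ell\leq z$. Put
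$$\cO=\prod_{\ell\in S_0}\cO_\ell\times\prod_{q\notin S_0}\cP(\Z_q)\ \subset\ \cP(\widehat\Z).$$
The set $\cO\cap\cP(\Z)$ has density $\prod_{\ell\leq z}\rho_\ell$ and contains every
$\bP$ for which $X_\bP$ is everywhere locally soluble. We show that its elements have the
required number of soluble fibres, apart from a set of upper density $O(1/z)$.
The theorem follows on letting $z\to\infty$.

Let $a_j$ be the coefficient of $t_1^{d_j}$ in $P_j$. For any $\tau$, the leading coefficient
in $s$ of $F_j(\bP(\tau+s\be))$ is $a_j$ if $j\leq3$. For $j=4$ it is
$a_4^3$, $27a_1a_2a_3$ or their sum, according to the degrees.
Apart from a proportion $1/z$ of its volume, the unit cube of $\cP(\R)$ is a finite union of
compact boxes $\cR$, with disjoint interiors, on which these leading coefficients do not vanish.
It is enough to treat one such box. Let $\varepsilon_1,\ldots,\varepsilon_n$ be the signs of
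the leading coefficients on $\cR$.

Let $\mathcal G$ be the set of $\bP\in\cP(\widehat\Z)$ for which the following data exist:
a positive integer $D$ composed of primes of $S_0$, a soluble progression with signs
$\varepsilon_j$ whose modulus $M$ is divisible by all primes of $S_0$, and points
$\tau_\ell\in\Q_\ell^k$ such that
\begin{equation}\label{hit}
D\,\bP(\tau_\ell)\in\Omega_\ell\quad\text{for all }\ell\mid M.
\end{equation}
The same data serve for a residue class containing $\bP$, so $\mathcal G$ is open.
Given a point of $\prod_{\ell\in S_0}\cO_\ell$, choose $\tau_\ell$ with a smooth
$\Q_\ell$-soluble fibre, and choose $D$ so that the vectors $\bu^{(\ell)}=D\,\bP(\tau_\ell)$
are integral. Proposition \ref{exist} and Fubini's theorem now show that $\mathcal G$
contains almost all of $\cO$. Hence finitely many residue classes, each with fixed data,
cover $\cO$ up to measure $1/z$.

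Take $w\geq z$ larger than all the primes involved in these classes and data.
Subdivide their union into residue classes modulo a common $w$-smooth integer $M'$ divisible
by every prime $p\leq w$. Discard the classes on which the polynomial $F(\bP(t))$ is zero modulo
some prime $p\in(z,w]$. By (\ref{rare}) the remaining classes cover $\cO$ up to measure $O(1/z)$.
Since the boundary of $\cO$ is null, they cover $\cO\cap\cP(\Z)$ up to density $O(1/z)$.

Let $\cC$ be one of them. If $p\leq w$ does not divide $M$, then $p>z>\deg F(\bP(t))$,
so there is a $\tau_p\in\Z_p^k$ with $p\nmid F(\bP(\tau_p))$ for all $\bP\in\cC$.
These conditions and (\ref{hit}) persist, uniformly in $\bP\in\cC$, when the points
$\tau_\ell$ are moved slightly. Choose $\tau\in\Q^k$ with $w$-smooth denominators, close to
$\tau_\ell$ for all $\ell\leq w$, and let $M''$ be a large power of $\prod_{p\leq w}p$.
Then assumption (a) of Proposition \ref{disp} holds. Assumption (b) holds by the choice of the
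signs and the compactness of $\cR$. The curves $C_{\bP(t)}$ and $C_{D\bP(t)}$ are the same,
so the proportion of exceptions in $\cC\cap H\cR$ is $O(1/w)+o(1)$.
Summing over the disjoint classes $\cC$ finishes the proof. \hfill$\Box$

\subsection*{K3 surfaces}

\begin{cor}\label{k3}
Let $k=1$ and $d_1=\ldots=d_n=2$. For $100\%$ of $\bP$ such that $X_\bP$ is everywhere locally
soluble, the closure of $X_\bP$ in $\PP^1\times\PP^2$ is a K3 surface with a Zariski dense set
of rational points.
\end{cor}
{\em Proof.} Write the equation as $Q_0+tQ_1+t^2Q_2=0$, where the $Q_i$ are ternary cubic forms.
For $\bP$ outside a proper closed subset the $Q_i$ are linearly independent and, by Bertini's
theorem, the closure is a smooth surface of bidegree $(2,3)$, hence a K3 surface.

Consider the birational involution $\iota$ that fixes $(x:y:z)$ and sends $t$ to $-t-Q_1/Q_2$.
By linear independence, distinct fibres of $X_\bP$ are distinct plane cubics, and
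$Q_1/Q_2$ is non-constant on each of them. Thus $\iota$ carries the fibres given by
Theorem \ref{main} to distinct irreducible curves that dominate the $t$-line and have
infinitely many rational points.

Each smooth $C_\bu$ is an \'etale triple cover of an elliptic curve $E$, by a map defined
over $\Q[\bu]$, see Section \ref{sec-descent}. The points of $X_\bP$ whose image in $E$ is killed
by $2520$ form a curve $Z$ with at most $3\cdot2520^2$ components. So for large $|\bP|$ one of our
curves meets $Z$ in a finite set. Then infinitely many fibres have a rational point outside $Z$.
By Mazur's theorem \cite{Maz} the order of a rational torsion point of $E$ divides $2520$.
Hence each of these fibres has infinitely many rational points. \hfill$\Box$

\section{Descent and auxiliary primes}\label{sec-descent}

We recall descent by $3$-isogeny, see \cite{CP} and \cite[Introduction and \S1]{BF}.
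Let $N,a\in\Q$ be such that $N\Delta\neq0$, where $\Delta=a^3+27N$. The elliptic curve
$$E:\quad Y^2-aXY+NY=X^3$$
has the point $T=(0,0)$ of order $3$. Let $\phi\colon E\to E'$ be the isogeny with kernel
$\langle T\rangle$. The kernel of the dual isogeny $\widehat\phi$ is $\mu_3$, and the
$\widehat\phi$-covering of $E$ attached to $m\in\Q^\times/\Q^{\times3}$ is
$$C^{(m)}:\quad mx^3+m^{-1}y^3+Nz^3+axyz=0,\qquad (X,Y)=(-xy/z^2,\ mx^3/z^3).$$
Replacing $y$ by $u_1u_2y$ we see that
\begin{equation}\label{class}
C_\bu\cong C^{(m)},\quad\text{where}\quad N=u_1u_2u_3,\quad a=u_4,\quad m=u_1^2u_2.
\end{equation}

The classes $m\in\Q_\ell^\times/\Q_\ell^{\times3}$ with $C^{(m)}(\Q_\ell)\neq\emptyset$ form a
subgroup $\cL_\ell$, the image of $E(\Q_\ell)$. It contains $N$, which is the image of $-T$.
It is a locally constant function of $(N,a)$, because the curves $C^{(m)}$ are smooth and projective.
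The $\widehat\phi$-Selmer group is
$$\cS=\{m\in\Q^\times/\Q^{\times3}:m\in\cL_\ell\text{ for all }\ell\}.$$
By local duality the $\phi$-Selmer group $\cS'$ consists of the Galois characters $\chi$
with values in $\F_3$ whose local components $\chi_\ell\colon\Q_\ell^\times\to\F_3$ vanish on
$\cL_\ell$. There is an exact sequence
\begin{equation}\label{seq}
\cS'\longrightarrow\Sel_3(E)\longrightarrow\cS,
\end{equation}
and the image of the second map is the kernel of the Cassels--Tate pairing on $\cS$.
This pairing is alternating \cite{Ca4}, and $N$ lies in its kernel.

\begin{lem}\label{local}
Let $\ell\neq3$ and $N,a\in\Z_\ell$.

{\rm (i)} If $\ell\nmid N\Delta$, then $\cL_\ell$ is the group of classes of units.

{\rm (ii)} If $\ell\nmid N$ and $\ell\mid\Delta$, then $\cL_\ell$ is trivial.

{\rm (iii)} If $3\nmid v_\ell(N)$, and $\ell\equiv2\bmod3$ or $\ell\nmid a$, then
$\cL_\ell=\Q_\ell^\times/\Q_\ell^{\times3}$.

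{\rm (iv)} If $a=0$ and $\ell\equiv1\bmod3$, then $\cL_\ell$ is cyclic.
\end{lem}
{\em Proof.} Let $N$ and $m$ be units. The curve $C^{(\ell m)}$ is isomorphic to
$$\ell mx^3+\ell^2m^{-1}y^3+Nz^3+\ell axyz=0.$$
In an integral solution $\ell$ divides $z$, then $x$, then $y$. So in (i) and (ii) the group
$\cL_\ell$ consists of classes of units. In (i) the curve $C^{(m)}$ has smooth reduction and
hence a $\Q_\ell$-point. In (ii) suppose that $m$ is not a cube, and let $\vartheta\in\F_{\ell^3}$
be a cube root of $m$. The reduction of the cubic form is the norm of
$\vartheta x+\vartheta^{-1}y-az/3$, which has no non-trivial zero over $\F_\ell$.

In (iii) it is enough to show that $\cL_\ell$ contains every unit $m$. If $\ell\equiv2\bmod3$,
then $m$ is a cube. If $\ell\nmid a$, the reduction of $C^{(m)}$ has a smooth point with $x=y=1$.

In (iv) the case $3\mid v_\ell(N)$ follows from (i) by scaling $z$. Otherwise let $m$ be a unit
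that is not a cube. For $(x,y)\neq(0,0)$ the valuation of $mx^3+m^{-1}y^3$ is a finite multiple
of $3$, so $m\notin\cL_\ell$. Thus $\cL_\ell$ is a proper subgroup of a group of order $9$.
\hfill$\Box$

\medskip

We use the following case of \cite[Thm.~1.1]{OA}.

\begin{theo}[The $3$-converse theorem]\label{converse}
If the $3^\infty$-Selmer group of an elliptic curve $E$ over $\Q$ has $\Z_3$-corank one,
then $E(\Q)$ has rank one.
\end{theo}

\begin{lem}\label{criterion}
Suppose that $\cS'=0$, and that the kernel of the Cassels--Tate pairing on $\cS$ has
dimension $2$ and contains $m$. Then $C^{(m)}(\Q)$ is infinite.
\end{lem}
{\em Proof.} By (\ref{seq}) we have $\dim\Sel_3(E)=2$, while $\dim E(\Q)[3]=1$.
The difference is the sum of the $3^\infty$-Selmer corank and the $3$-rank of the quotient of the
Tate--Shafarevich group by its maximal divisible subgroup. The second term is even
\cite{Ca4}, so the corank is one. By Theorem \ref{converse} the rank is one, hence
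$E(\Q)/3E(\Q)=\Sel_3(E)$. It follows that $m$ is in the image of $E(\Q)$.
So $C^{(m)}$ has a rational point, and it is isogenous to $E$. \hfill$\Box$

\subsection*{Auxiliary primes}

From now on we fix the data of Proposition \ref{exist}.

\begin{lem}\label{aux}
Let $1\leq j\leq n$, and let $\mathcal Q$ be a set of primes outside $S_0$ with
$\sum_{q\in\mathcal Q}1/q=\infty$. For $q\in\mathcal Q$ let $Z_q\subset\F_q^n$ be a set of
$\gg q^{n-1}$ points at which $F_j$ vanishes and the other $F_i$ do not.
For almost all $(\bP_q)$ there are infinitely many $q\in\mathcal Q$ with the following property:
for each $e\in\{1,2\}$ there is a $\bu^{(q)}\in D\,\bP_q(\Z_q^k)$ with reduction in $Z_q$
and $v_q(F_j(\bu^{(q)}))=e$.
\end{lem}
{\em Proof.} The gradient of $F_j$ does not vanish on $Z_q$. The values at $0$ of $D\bP_q$ and of
its derivative in $t_1$ are independent and uniformly distributed modulo $q$. So with probability
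$\gg1/q$ the vector $D\bP_q(0)$ reduces into $Z_q$ and $0$ is a simple root of
$F_j(D\bP_q(s\be))$ modulo $q$. By Hensel's lemma this polynomial in $s$ then maps $q\Z_q$ onto
$q\Z_q$. These events are independent for different $q$, so the Borel--Cantelli lemma applies.
\hfill$\Box$

\medskip

We call such a prime $q$, together with $\bu^{(q)}$, an {\em auxiliary prime of type $j$ and exponent $e$}.
Unless stated otherwise $e=1$, and $Z_q$ consists of all the $(q-1)^{n-1}$ points at which only $F_j$
vanishes. We shall choose finitely many distinct auxiliary primes in succession. The sets
$\mathcal Q$ and $Z_q$ may depend on the primes chosen earlier, but only countably many
possibilities arise. Hence for almost all $(\bP_q)$ all our choices can be made.

Let $S$ be the union of $S_0$ and the set of auxiliary primes. Put
$$c_j=\varepsilon_j\prod_{\ell\in S}\ell^{\,v_\ell(F_j(\bu^{(\ell)}))}.$$
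Adding an auxiliary prime $q$ of type $j$ and exponent $e$ multiplies $c_j$ by $q^e$ and does not
change the other $c_i$. When all the choices have been made, we let $M$ be a large power of
$\prod_{\ell\in S}\ell$, and let $\Omega$ be the class modulo $M$ with $\bu^{(\ell)}\in\Omega_\ell$
for all $\ell\in S$. This is a progression satisfying (a), (b), (c) of Proposition \ref{exist}.
It remains to choose the auxiliary primes so that it is soluble.

Put $M_0=3\prod_{\ell\in S_0}\ell$. Every element of $(\Z/M_0)^\times$ is a product of one or
two classes congruent to $2$ modulo $3$. We always begin with a set $S_1$ of auxiliary primes of
type $1$, one in each of these classes. A cubic character unramified outside $S_0$ is a
Dirichlet character modulo $M_0$, and $\cL_q$ is the full group for $q\in S_1$ by
Lemma \ref{local}(iii). Thus for the curve (\ref{class}) with $\bu\in\Omega$,
\begin{equation}\label{dual}
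\text{an element of $\cS'$ unramified outside $S_0$ is zero.}
\end{equation}

Let $\Lambda'(m)=\log m$ if $m$ is prime, and $\Lambda'(m)=0$ otherwise.
In the notation of Definition \ref{prog}(iii), write $L=\log Y$ and
$\cB=I_1\times\ldots\times I_n$. For $j\leq3$, as $u_j$ runs over its class modulo $q$,
the integer $u_j/c_j$ runs over a class modulo $q/|c_j|$. This modulus has the same prime factors
as $q$. If the class is invertible, the Siegel--Walfisz theorem gives, for any $A'>0$,
\begin{equation}\label{sw}
\sum_{u_j\in I_j,\ u_j\equiv u_{0,j}\bmod q}\Lambda'(u_j/c_j)=\frac{|I_j|}{\varphi(q)}+O(YL^{-A'}).
\end{equation}
Otherwise the sum has at most one non-zero term.

\section{Hesse cubics}\label{sec-hesse}

In this section we prove Proposition \ref{exist} for $n=4$.

For $\ell\in S_0$ let $\cL_\ell$ be the group attached to $\bu^{(\ell)}$. Let $W$ be the
$\F_3$-vector space, written multiplicatively, whose basis consists of the primes of
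$S_0\cup S_1$ and three symbols $\pi_1,\pi_2,\pi_3$. For $\ell\in S_0$ we map $W$ to
$\Q_\ell^\times/\Q_\ell^{\times3}$ by sending $\pi_j$ to $u^{(\ell)}_j/c_j$. Let $V\subset W$
consist of the elements that map into $\cL_\ell$ for all $\ell\in S_0$. As $-1$ is a cube, we can
regard $c_1,c_2,c_3$ as elements of $W$. By (\ref{class}) and local solubility, $V$ contains
the independent elements
$$N=\prod_{j=1}^3c_j\pi_j,\qquad m=(c_1\pi_1)^2c_2\pi_2.$$
Let $r=\dim V-2$. Choose linear forms $\lambda_1,\ldots,\lambda_r\colon W\to\F_3$ that vanish at
$N$ and $m$ and have independent restrictions to $V$.

Fix $i\leq r$. By Kummer theory and Chebotarev's theorem, a positive density of primes
$q\equiv1\bmod3$ admit a surjective character $\eta\colon\F_q^\times\to\F_3$ with
$\eta(\ell)=\lambda_i(\ell)$ for all $\ell\in S_0\cup S_1$. For such $q$ put
$$Z_q=\{\bu\in(\F_q^\times)^4:\ F_4(\bu)=0,\ \ \eta(u_j/c_j)=\lambda_i(\pi_j)\text{ for }j=1,2,3\}.$$
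Since $\lambda_i(N)=0$, the last three conditions make $u_1u_2u_3$ a cube.
Hence $\#Z_q=(q-1)^3/9$, and Lemma \ref{aux} gives an auxiliary prime $q_i$ of type $4$,
with character $\eta_i$. After choosing $q_1,\ldots,q_r$ we add, if necessary, one auxiliary prime
of type $4$ congruent to $2$ modulo $3$, so that $f_4\equiv2\bmod3$ on $\Omega$.
These choices do not affect $c_1,c_2,c_3$. We take $M$ so large that, for $\ell\in S_0$,
the group $\cL_\ell$ and the classes of $u_1,u_2,u_3$ modulo $\Q_\ell^{\times3}$ are constant on $\Omega$.

\begin{lem}\label{hesse}
If $\bu\in\Omega$ and the numbers $p_j=f_j(\bu)$, for $j=1,\ldots,4$, are distinct primes,
then $C_\bu(\Q)$ is infinite.
\end{lem}
{\em Proof.} Embed $W$ in $\Q^\times/\Q^{\times3}$ by $\pi_j\mapsto p_j$. Then $N$ and $m$ are as in
(\ref{class}), and $\eta_i$ agrees with $\lambda_i$ on $W$. For $j\leq3$ the prime $p_j$ does not
divide $u_4$, because it does not divide $\Delta=c_4p_4$. By Lemma \ref{local} the group
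$\cL_\ell$ is the full group for $\ell\in S_1\cup\{p_1,p_2,p_3\}$, and is trivial for
$\ell=q_i$. For every other $\ell\notin S_0$ it is the group of classes of units. This includes the
remaining divisors of $\Delta$, since they are congruent to $2$ modulo $3$. Thus $\cS$ is the
common kernel of the $\lambda_i$ on $V$, that is, $\cS=\langle N,m\rangle$. The Cassels--Tate
pairing is alternating and has $N$ in its kernel, so it is zero.

Let $\chi\in\cS'$. An element $v\in V$ lies in $\cL_\ell$ for all $\ell\neq q_1,\ldots,q_r$, so
global reciprocity gives $\sum_i\chi_{q_i}(v)=0$. On units $\chi_{q_i}$ is a multiple of $\eta_i$.
Since the $\lambda_i$ are independent on $V$, all these multiples are zero. Hence $\chi$ is
unramified outside $S_0$, and $\chi=0$ by (\ref{dual}). Now apply Lemma \ref{criterion}.
\hfill$\Box$

\subsection*{Prime values of $u_4^3+27u_1u_2u_3$}

Define $\Phi(\bu)=\prod_{j=1}^4\log p_j$ for $\bu$ as in Lemma \ref{hesse}, and $\Phi(\bu)=0$
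otherwise. We need to prove (\ref{equi}). Only $O(Y^3)$ points of $\cB$ satisfy $f_i=f_j$ for some
$i\neq j$, so we can replace $\Phi$ by $\prod_j\Lambda'(f_j)$. We can also assume that
$f_j(\bu_0)$ is coprime to $q$ for $j\leq3$, since otherwise the sum is $O(Y^3L^4)$.

Let $X=28Y^3$, so that $0<f_4\leq X$ on $\cB$. Let $R\geq q$ be a large fixed power of $L$,
and write $e(\theta)=e^{2\pi i\theta}$. We use the approximation to $\Lambda'$ of
Heath-Brown \cite{HB},
$$\Lambda_R(m)=\sum_{h\leq R}\frac{\mu(h)}{\varphi(h)}\sum_{b\in(\Z/h)^\times}e(bm/h).$$
Put $g(\theta)=\sum_{1\leq m\leq X}(\Lambda'(m)-\Lambda_R(m))e(m\theta)$. Then
\begin{equation}\label{fourier}
\|g\|_\infty\ll XL^4R^{-1/2},\qquad \|g\|_2^2\ll XL.
\end{equation}
Indeed, suppose that $|\theta-b/h|\leq R/(hX)$ for a reduced fraction with $h\leq R$.
By \cite[Lemma 3.1]{V} the sum with $\Lambda'$ cancels the corresponding term of $\Lambda_R$, up to
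$O(Xe^{-c\sqrt L})$ for some $c>0$. The other terms of $\Lambda_R$ contribute $O(R^3)$.
If there is no such fraction, the sum with $\Lambda'$ is $O(XL^4R^{-1/2})$ by Dirichlet's
approximation theorem and Vinogradov's estimate \cite[Thm.~3.1]{V}. The sum with $\Lambda_R$ is then
$O(XL/R+R^3)$, the first term coming from the nearest fraction. The second bound in (\ref{fourier})
follows from Parseval's identity, since
$\sum_{m\leq X}\Lambda_R(m)^2=X\sum_{h\leq R}\mu(h)^2/\varphi(h)+O(R^4)$.

With each $u_j$ running over its residue class in $I_j$, define
$$g_1(\theta)=\sum_{u_1,u_2,u_3}e(27u_1u_2u_3\theta)\prod_{j=1}^3\Lambda'(u_j/c_j),\qquad
g_2(\theta)=\sum_{u_4}e(u_4^3\theta).$$
The mean square of the ternary divisor function gives $\|g_1\|_2^2\ll Y^3L^{14}$.
We also have $\|g_2\|_{10}^{10}\ll Y^7$. This follows from the classical bound for
the complete cubic Weyl sum \cite[Ch.~2]{V}, because the tenth moment counts solutions of an equation.
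The error made by replacing $\Lambda'(f_4)$ by $\Lambda_R(f_4)$ in our sum is
$\int_0^1g(-c_4\theta)g_1(\theta)g_2(\theta)\,d\theta$. By H\"older's inequality its
absolute value is at most
$$\|g\|_\infty^{1/5}\,\|g\|_2^{4/5}\,\|g_1\|_2\,\|g_2\|_{10}\ \ll\ Y^4L^9R^{-1/10}.$$
This is $O(Y^4L^{-A})$ when $R$ is a large enough power of $L$.

It remains to evaluate
$$\sum_{h\leq R}\frac{\mu(h)}{\varphi(h)}\sum_{\substack{\bu\in\cB\\ \bu\equiv\bu_0\bmod q}}
\ \prod_{j=1}^3\Lambda'(u_j/c_j)\prod_{p\mid h}\big(p\,{\bf 1}_{p\mid f_4(\bu)}-1\big).$$
The last product depends only on $\bu$ modulo $q'={\rm lcm}(q,h)$, and its factors with $p\mid q$
are constant. Apply (\ref{sw}) with modulus $q'$. Up to a negligible error, the weights
$\prod_{j\leq3}\Lambda'(u_j/c_j)$ have total mass $\vol(\cB)/(\varphi(q)^3q)$. This mass is spread
evenly over the classes in which $u_1u_2u_3$ is a unit at every prime $p\mid h$ with $p\nmid q$.
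For such $p$ we have $p\mid f_4(\bu)$ with probability exactly $1/p$, by (\ref{count}), so the factor at
$p$ has mean zero. Hence only the divisors $h$ of $q$ contribute, and we obtain
$$\frac{\vol(\cB)}{\varphi(q)^3q}\prod_{p\mid q}\left(1-\frac{p\,{\bf 1}_{p\mid f_4(\bu_0)}-1}{p-1}\right)
=\delta\,\frac{\vol(\cB)}{\varphi(q)^4}.$$
This proves (\ref{equi}), and with it Proposition \ref{exist} for $n=4$. \hfill$\Box$

\section{Diagonal cubics}\label{sec-diag}

In this section we prove Proposition \ref{exist} for $n=3$. We write $\cS(N)$ for the Selmer group
$\cS$ of the curve $Y^2+NY=X^3$. All auxiliary primes will be congruent to $2$ modulo $3$.

Let $N$ be a non-zero integer whose prime factors outside $S_0$ are congruent to $2$ modulo $3$.
Let $q\equiv-1\bmod M_0$ be a prime not dividing $N$. Then $q$ is a cube in $\Q_\ell$ whenever
$\ell\in S_0$ or $\ell\mid N$. By Lemma \ref{local}, multiplying $N$ by $q$ or $q^2$ changes only
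$\cL_q$, which passes from the trivial group to the full group. As $q\in\cL_\ell$ for all
$\ell\neq q$, we obtain
\begin{equation}\label{add}
\cS(Nq)=\cS(Nq^2)=\cS(N)\oplus\langle q\rangle.
\end{equation}

After $S_1$ we choose, for each $j$, one or two auxiliary primes of type $j$ so that
$u_j^{(\ell)}/c_j\in-1+M_0\Z_\ell$ for all $\ell\in S_0$. If $\cS(c_1c_2c_3)$ has even dimension,
we add an auxiliary prime $q\equiv-1\bmod M_0$ of type $1$ and exponent $2$. This preserves the
congruences. By (\ref{add}) the space $V_0=\cS(c_1c_2c_3)$ now has odd dimension.
It contains $c_1^2c_2$, by local solubility at $S_0$ and Lemma \ref{local} elsewhere.
For large $M$ we have $f_j\equiv-1\bmod M_0$ on $\Omega$.

Let $\bu\in\Omega$ be such that the $p_j=f_j(\bu)$ are distinct primes, and let $N$ and $m$ be as in
(\ref{class}). For $\ell\notin S_0$ the group $\cL_\ell$ contains all units, so $\cS'=0$ by
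(\ref{dual}). By (\ref{add}),
$$\cS(N)=V\oplus\langle N\rangle,\quad\text{where}\quad V=V_0\oplus\langle p_1,p_2\rangle.$$
Let $\alpha_1,\ldots,\alpha_r$ be the basis of $V$ that consists of a fixed basis of $V_0$,
represented by products of primes of $S$, followed by $\alpha_{r-1}=p_1$ and $\alpha_r=p_2$.
The coordinates of $m\in V$ do not depend on $\bu$ and are not all zero. Since $r$ is odd, we can
fix an alternating matrix $(g_{ij})$ over $\F_3$ whose kernel is spanned by $m$. We view the
Cassels--Tate pairing as taking values in $\F_3$. By Lemma \ref{criterion}, $C_\bu(\Q)$ is infinite if
\begin{equation}\label{target}
\langle\alpha_i,\alpha_j\rangle=g_{ij}\quad\text{for all }i<j.
\end{equation}
Define $\Phi(\bu)=3^{r(r-1)/2}\prod_{j=1}^3\log p_j$ if the $p_j$ are distinct primes and
(\ref{target}) holds, and $\Phi(\bu)=0$ otherwise. We need to prove (\ref{equi}).

\subsection*{Variation of the Cassels--Tate pairing}

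Let $\overline\Q\subset\mathbb C$, $G={\rm Gal}(\overline\Q/\Q)$ and $\zeta=e^{2\pi i/3}$.
Using $\zeta$, identify $\mu_3$ with $\F_3$, on which $G$ acts by the cyclotomic character
$\omega\colon G\to\{\pm1\}$. Cube roots of rational numbers are always taken to be real.
For $\alpha\in\Q^\times$ define the cocycle $\kappa_\alpha$ by
$\sigma(\alpha^{1/3})=\zeta^{\kappa_\alpha(\sigma)}\alpha^{1/3}$. Since $\omega^2=1$, the cup product
$$(\kappa_\alpha\cup\kappa_\beta)(\sigma,\tau)=\kappa_\alpha(\sigma)\omega(\sigma)\kappa_\beta(\tau)$$
takes values in the trivial module $\F_3$.

The cube roots of $s$ distinct primes generate a field of degree $3^s$. So for each prime $v$ we can
fix an embedding $\overline\Q\to\overline\Q_v$ that sends $\ell^{1/3}$ into $\Q_v$ for every prime $\ell$
that is a cube in $\Q_v$. Let $G_v\subset G$ be the resulting decomposition group. For every such
$\ell$ the cocycle $\kappa_\ell$ vanishes on $G_v$.

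\begin{lem}\label{psi}
Let $\alpha=\alpha_i$ and $\beta=\alpha_j$, where $i<j$. There is a continuous function
$\psi\colon G\to\F_3$ with $d\psi=\kappa_\alpha\cup\kappa_\beta$ such that the homomorphism
$$\varrho=\begin{pmatrix}1&\omega\kappa_\alpha&-\psi\\0&\omega&\kappa_\beta\\0&0&1\end{pmatrix}
\colon\ G\longrightarrow{\rm GL}_3(\F_3)$$
is unramified at all primes not dividing $3\alpha\beta$.
\end{lem}
{\em Proof.} The group ${\rm H}^2(\Q_v,\F_3)$ is zero unless $v\equiv1\bmod3$. For such $v$ the
classes of $\alpha$ and $\beta$ lie in the cyclic group $\cL_v$, so their cup product vanishes.
By restriction to $\Q(\zeta)$ and the local-global principle for the Brauer group,
${\rm H}^2(\Q,\F_3)$ injects into the product of the local groups. Hence $\psi$ exists.
The equation for $d\psi$ says that $\varrho$ is a homomorphism.

If $\ell\nmid3\alpha\beta$, the inertia group at $\ell$ maps to the centre of the image of $\varrho$.
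The restriction of $\psi$ to it is therefore a tame character invariant under Frobenius.
If it is non-zero, then $\ell\equiv1\bmod3$ and it is the restriction of a cubic character of $G$ of
conductor $\ell$. Subtracting finitely many such characters from $\psi$ proves the lemma. \hfill$\Box$

\medskip

We fix such a function $\psi_{ij}$, depending only on the pair of integers $(\alpha_i,\alpha_j)$.
All units of $\Z_{p_3}$ are cubes, so the $\kappa_{\alpha_i}$ vanish on $G_{p_3}$.
Thus $\psi_{ij}$ restricts to an unramified character of $G_{p_3}$.

\begin{lem}\label{variation}
We have $\langle\alpha_i,\alpha_j\rangle=b_{ij}\pm\psi_{ij}(\Frob_{p_3})$, where the sign is fixed,
and $b_{ij}\in\F_3$ depends on $p_1$ and $p_2$ but not on $p_3$.
\end{lem}
{\em Proof.} Write $\alpha,\beta,\psi$ for $\alpha_i,\alpha_j,\psi_{ij}$. The points $T$ and
$T'=(-N^{2/3},\zeta N)$ form a basis of $E[3]$. The automorphism $(X,Y)\mapsto(\zeta X,Y)$ fixes $T$
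and sends $T'$ to $T'\pm T$. So, after possibly changing the signs of $T$ and $T'$, the point
$\phi(T')$ corresponds to $\zeta$ and
$$\sigma T'=\omega(\sigma)\big(T'+\kappa_N(\sigma)T\big)\quad\text{for all }\sigma\in G.$$
This basis is transported from the curve with $N=1$ by $(X,Y)\mapsto(N^{2/3}X,NY)$.
Hence neither these signs nor the Weil pairing of $T$ and $T'$ depend on $N$.

A cochain $\xi T+\kappa_\alpha T'$ is a cocycle if and only if $d\xi=-\kappa_N\cup\kappa_\alpha$.
Since $\alpha\in\cS(N)$, there is such a cocycle on $G$, see \cite[Lemma 1.1]{BF}. For each $v$ there is
also a cocycle $\xi_vT+\kappa_\alpha T'$ on $G_v$ whose class comes from $E(\Q_v)$. By
\cite[Def.~1.2]{BF} we have, up to a fixed sign,
$$\langle\alpha,\beta\rangle=\sum_v\inv_v\big((\xi-\xi_v)\cup\kappa_\beta\big).$$
The real place contributes nothing. The cochain $\xi\cup\kappa_\beta-\kappa_N\cup\psi$ is a
$2$-cocycle on $G$ with values in $\mu_3$, so its local invariants add up to zero. The sum therefore equals
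$$\sum_v\inv_v\big(\kappa_N\cup\psi-\xi_v\cup\kappa_\beta\big).$$

If $v\notin S\cup\{p_1,p_2,p_3\}$, then $v\neq3$ and $E$ has good reduction at $v$. All the cochains
are then unramified, and the term is zero.

If $v\in S\cup\{p_1,p_2\}$, then $p_3^{1/3}\in\Q_v$. Thus $\kappa_N=\kappa_{N/p_3}$ on $G_v$.
Moreover, $(X,Y)\mapsto(p_3^{2/3}X,p_3Y)$ is a $\Q_v$-isomorphism between the curves attached to
$N/p_3$ and $N$ that respects our bases. So $\xi_v$ can be chosen independently of $p_3$, and the term
does not depend on $p_3$.

If $v=p_3$, then $\kappa_\alpha=\kappa_\beta=0$ on $G_v$. Since $\psi$ is an unramified character of
$G_v$ and $N$ has valuation $1$, the term is $\pm\psi(\Frob_{p_3})$, with a universal sign.
\hfill$\Box$

\subsection*{Equidistribution of the symbols}

For a family $\lambda=(\lambda_{ij})_{i<j}$ of elements of $\F_3$ put
$\psi_\lambda=\sum\lambda_{ij}\psi_{ij}$. Detecting (\ref{target}) by additive characters and using
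Lemma \ref{variation}, we get, for distinct primes $p_j$,
$$\Phi(\bu)=\prod_{j=1}^3\log p_j\cdot\sum_\lambda z_\lambda(p_1,p_2)\,\zeta^{\psi_\lambda(\Frob_{p_3})},$$
where $|z_\lambda|=1$ and $z_0=1$. By (\ref{sw}) the term $\lambda=0$ gives the right hand side of
(\ref{equi}). The following lemma disposes of the other terms.

\begin{lem}\label{cancel}
Let $\lambda\neq0$ and $A>0$. Let $I$ be the intersection of a subinterval of $[1,Y]$ with a residue
class of modulus at most $L^A$. Then
$$\sum_{p_1,p_2\leq Y}\Big|\sum_{p_3\in I}\zeta^{\psi_\lambda(\Frob_{p_3})}\log p_3\Big|\ll_A Y^3L^{-A},$$
where $p_1,p_2,p_3$ run over distinct primes outside $S$ congruent to $-1$ modulo $M_0$.
\end{lem}
{\em Proof.} Let $j$ be the largest index such that $\lambda_{ij}\neq0$ for some $i<j$, and let
$$K=\Q(\alpha_1^{1/3},\ldots,\alpha_{j-1}^{1/3}).$$
The coboundary of $\psi_\lambda$ vanishes on $G_K={\rm Gal}(\overline\Q/K)$, so
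$\zeta^{\psi_\lambda}$ restricts to a character $\nu$ of $G_K$. We regard $\nu$ as a Hecke character.
Since cube roots of units in $\Q_{p_3}$ exist and are unique, $K$ has exactly one prime ideal
$\mathfrak p$ of norm $p_3$. We have $\zeta^{\psi_\lambda(\Frob_{p_3})}=\nu(\mathfrak p)$.

If $\sigma,\tau\in G$ fix $\zeta$, their commutator fixes all cube roots of rational numbers, so it lies
in $G_K$. For $\psi$ as in Lemma \ref{psi}, multiplication of matrices gives
\begin{equation}\label{comm}
\psi(\sigma\tau\sigma^{-1}\tau^{-1})=\kappa_\alpha(\tau)\kappa_\beta(\sigma)-\kappa_\alpha(\sigma)\kappa_\beta(\tau).
\end{equation}
By Kummer theory, we can prescribe $\kappa_\alpha(\sigma)$ and $\kappa_\alpha(\tau)$ arbitrarily for any
finite set of $\alpha$ independent modulo cubes. In particular, $\nu$ is non-trivial on some commutator.

Suppose first that $j\leq r-2$. Then $K$ and $\nu$ do not depend on $p_1$ and $p_2$.
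A Dirichlet character $\chi$ is trivial on the commutators of $G$, so $\nu\cdot(\chi\circ{\rm N}_{K/\Q})$
is not a real character, and its $L$-function has no exceptional zero. If $\chi$ has modulus at most
$M_0L^A$, the prime ideal theorem for Hecke characters \cite[Thms.~5.13 and 5.35]{IK} gives
$$\sum_{{\rm N}\mathfrak p\leq y}\nu(\mathfrak p)\chi({\rm N}\mathfrak p)\log{\rm N}\mathfrak p
\ll Ye^{-c\sqrt L}$$
for some $c>0$ and all $y\leq Y$. Prime ideals of degree greater than one contribute $O(Y^{1/2}L)$.
Detecting the congruence conditions by the characters $\chi$ proves the lemma in this case.

Now let $j\geq r-1$. Then $b=\alpha_j$ is one of $p_1,p_2$, and we fix the other. The field $K$ does not
depend on $b$. Write $\nu_b$ for $\nu$, with $\nu_b(\mathfrak a)=0$ if $\mathfrak a$ is not coprime to
$Mp_1p_2$. For $b\neq b'$ the character $\nu_b\overline\nu_{b'}$ is non-trivial, by (\ref{comm}) and the
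independence of $\alpha_1,\ldots,\alpha_{j-1},b,b'$ modulo cubes. The extension of $K$ that it defines
has bounded degree over $\Q$, and is ramified only at $S$ and at no more than three other primes,
each at most $Y$. Hence the discriminant of $K$ and the norm of the conductor are $Y^{O(1)}$.
By Mellin inversion and the convexity bound on the critical line, there is a constant $C$ such that
$$\sum_{\mathfrak a}\nu_b(\mathfrak a)\overline{\nu_{b'}(\mathfrak a)}\,e^{-{\rm N}\mathfrak a/Z}\ll Y^CZ^{1/2}
\qquad(b\neq b',\ Z\geq1).$$
For $b=b'$ the sum is $O_\epsilon(Z^{1+\epsilon})$, because the number of ideals of given norm is
bounded by a divisor function. Both estimates are uniform in the fixed prime.

We amplify with H\"older's inequality, as in \cite[\S21]{FI}. Fix an integer $J\geq2C+2$ and put
$$Z=Y^J,\qquad U_b=\sum_{p_3\in I}\frac{\log p_3}{L}\,\nu_b(\mathfrak p).$$
We may allow $p_3=b$ here, as that term vanishes. Then
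$U_b^J=\sum_{\mathfrak a}\gamma_{\mathfrak a}\nu_b(\mathfrak a)$, where the $\gamma_{\mathfrak a}$
do not depend on $b$, satisfy $|\gamma_{\mathfrak a}|\leq J!$, and are supported on at most $Z$ ideals of
norm at most $Z$. For suitable complex numbers $w_b$ of absolute value $1$, the Cauchy--Schwarz
inequality gives
$$\sum_b|U_b|^J=\sum_{\mathfrak a}\gamma_{\mathfrak a}\sum_bw_b\nu_b(\mathfrak a)
\ll Z^{1/2}\Big(\sum_{\mathfrak a}e^{-{\rm N}\mathfrak a/Z}\Big|\sum_bw_b\nu_b(\mathfrak a)\Big|^2\Big)^{1/2}.$$
On expanding the square and taking $\epsilon=1/(2J)$, this is
$$\ll Z^{1/2}\big(YZ^{1+\epsilon}+Y^{C+2}Z^{1/2}\big)^{1/2}\ll Y^{J+3/4}.$$
Therefore $\sum_b|U_b|\ll Y^{1-1/J}\,Y^{1+3/(4J)}=Y^{2-1/(4J)}$. Multiplying by $L$ and summing over the
fixed prime proves the lemma. \hfill$\Box$

\medskip

This establishes (\ref{equi}) and completes the proof of Proposition \ref{exist}, and hence of
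Theorem \ref{main}.

\end{document}
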